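# The Morton–Silverman conjecture holds on average, and its exceptions are sparse

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Olechnowicz's Averaged Uniform Boundedness Conjecture, for all dimensions, degrees and field degrees. We also prove his Strong Zero-Density Conjecture, with the optimal exponent. For rational maps of $\mathbb P^1$, we show that the Morton–Silverman and dynamical Lang conjectures hold, with constants depending on $\varepsilon$, for all but $O(X^\varepsilon)$ conjugacy classes of height at most $X$. There are analogous results for $\mathbb P^N$ and for abelian varieties. All of these follow from one covering theorem for points of small canonical height.

## 1. Introduction

Fix $N\ge1$ and $d\ge2$. The endomorphisms of $\mathbb P^N$ of degree $d$ form an open set $\mathrm{End}\subset\mathbb P^\nu$, where $\nu=(N+1)\binom{N+d}{d}-1\ge5$. Write $\mathrm{Prep}(f,K)$ for the set of $K$-rational preperiodic points of $f$, and $\hat h_f$ for the canonical height. Let $H$ be the absolute multiplicative height and $h=\log H$.

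Morton and Silverman [MS] conjectured that $\#\mathrm{Prep}(f,K)$ is bounded in terms of $d$, $N$ and $[K:\mathbb Q]$. For $N=1$, the dynamical Lang conjecture [Si, Conj. 4.98] predicts that every non-preperiodic $P\in\mathbb P^1(K)$ satisfies
$$\hat h_f(P)\gg\max\{h_M(f),\ \log \mathrm N\mathfrak R_f\}.$$
Here $h_M$ is a height on moduli space and $\mathfrak R_f$ is the minimal resultant.

### Previous results

*Individual maps.* For $N=1$, Benedetto [Be] (polynomials) and Yap [Ya] (rational maps) bound $\#\mathrm{Prep}(f,K)$ by $O(s\log s)$, where $s$ counts the bad places. Looper [Lo] deduces both conjectures for polynomials from a generalized $abc$ conjecture. R. Zhang [RZ] proves uniform boundedness for $z^d+t$, $d\geq4$, over each number field. The case $d=2$ is open. Ji and Xie [JX] treat one-parameter families over function fields.

*Statistical results.* Le Boudec and Mavraki [LM] proved average versions of both conjectures for polynomials over $\mathbb Q$. For one-parameter families on $\mathbb P^1$ over a number field, Olechnowicz [Ol] showed that the parameters with non-generic preperiodic points have density zero. He made two conjectures.

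- The *Strong Zero-Density Conjecture* asks for a power saving in this density statement. He obtained the exponent $3/4+\varepsilon$ for special families, but the conjecture was open even for $z^2+t^2$.
- The *Averaged Uniform Boundedness Conjecture* is Theorem 1 below. He records no known case of it.

*Abelian varieties.* Uniform boundedness of torsion is known for elliptic curves [Me]. Density-one versions of the Lang–Silverman height conjecture are known over $\mathbb Q$ for elliptic curves [LB] and for odd hyperelliptic Jacobians [LT]. Both conjectures hold over function fields of characteristic zero [LY], and over number fields under a Szpiro-type conjecture [GG].

### New results

**Theorem 1 (Averaged Uniform Boundedness Conjecture).** *Let $D\ge1$, and let $\mathcal F(X)$ be the set of $f\in\mathrm{End}(\overline{\mathbb Q})$ with $[\mathbb Q(f):\mathbb Q]\le D$ and $H(f)\le X$. Then*
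$$\limsup_{X\to\infty}\frac1{\#\mathcal F(X)}\sum_{f\in\mathcal F(X)}\#\mathrm{Prep}(f,\mathbb Q(f))<\infty .$$

**Theorem 2 (Strong Zero-Density Conjecture).** *Let $K$ be a number field of degree $D$. Let $S\subset\mathbb P^m_K$, $m\geq1$, be a dense open set and $t\mapsto f_t$ a $K$-morphism $S\to\mathrm{End}$, with generic member $f$. The number of $t\in S(K)$ with $H(t)\le X$ for which specialization $\mathrm{Prep}(f,K(S))\to\mathrm{Prep}(f_t,K)$ is not bijective is*
$$O(X^{D})\quad\text{if } m=1,\qquad O_\varepsilon(X^{D(m+1/2)+\varepsilon})\quad\text{in general.}$$
*The average of $\#\mathrm{Prep}(f_t,K)$ over $H(t)\le X$ is $\#\mathrm{Prep}(f,K(S))+O_\varepsilon(X^{-D/2+\varepsilon})$.*

There are $\asymp X^{D(m+1)}$ parameters in all. The conjecture is the case $m=N=1$. There our exponent $1/2$ is the one that [Ol] derives from the full Morton–Silverman conjecture, and it is attained by $z^2+t$.

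Counting conjugacy classes gives much more. Fix a projective embedding of the moduli space $M=\mathrm{End}/\mathrm{PGL}_{N+1}$, with logarithmic height $h_M$.

**Theorem 3.** *Let $D\ge1$ and $\varepsilon>0$. There are constants $B,c>0$, a dense open $U\subset M$, and a set $\mathcal E\subset M(\overline{\mathbb Q})$ having $O(X^\varepsilon)$ elements with $h_M\le\log X$, with the following properties. Let $f$ be defined over a number field $K$ of degree at most $D$, with $[f]\notin\mathcal E$.*

*(a) If $[f]\in U$, then $\#\mathrm{Prep}(f,K)\le B$.*

*(b) If $P\in\mathbb P^N(K)$ has Zariski dense orbit, then $\hat h_f(P)\ge c\max\{1,h_M(f)\}$.*

*If $N=1$, then $U=M$, and $\log\mathrm N\mathfrak R_f$ may be included in the maximum in (b).*

**Corollary 4.** *For all but $O_\varepsilon(X^\varepsilon)$ numbers $t\in\mathbb Q$ with $H(t)\le X$, the map $z^2+t$ satisfies Poonen's conjecture: it has no rational cycle of length greater than $3$, and at most $9$ preperiodic points in $\mathbb P^1(\mathbb Q)$.*

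The bound recorded in [Ol] for this exceptional set is $O(X^{3/2})$.

**Theorem 5.** *Let $g,D\ge1$ and $\varepsilon>0$. There are $B,c>0$ such that the following holds for all but $O(X^\varepsilon)$ geometric isomorphism classes of principally polarized abelian varieties of dimension $g$ and stable Faltings height $h_F\le\log X$. Let $A/K$ be any member of the class with $[K:\mathbb Q]\le D$.*

*(a) If $A$ is geometrically simple, then $\#A(K)_{\rm tors}\le B$.*

*(b) If $P\in A(K)$ generates a Zariski dense subgroup, then its Néron–Tate height for the polarization is at least $c\max\{1,h_F(A)\}$.*

We do not prove the pointwise conjectures. The constants $B,c$ depend on $\varepsilon$, they are not explicit, and the exceptional sets are not shown to be empty.

### The method

Our starting point resembles an argument of Le Boudec and Mavraki [LM, Lemmas 2.5, 2.7 and 2.11]. If $\hat h_f(x)$ is small, then $x$ and $f(x)$ both have small Weil height. This forces heavy cancellation when $f$ is evaluated at $x$, and one can count the pairs $(f,x)$ for which it occurs. They detect the cancellation through congruences, using the superattracting fixed point of a polynomial.

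We work with a high iterate. If $H(f)\le X$ and $\hat h_f(x)\le d^{-n}\log X$, then $(f,x,f^n(x))$ has height at most $X^A$, with $A$ *independent of $n$*. This point lies on the graph of the $n$-th iterate, whose degree grows with $n$. The determinant method of Bombieri–Pila and Heath-Brown then confines such points to a few subvarieties, and we repeat the argument on these. The process stops only at subvarieties on which the degrees do not grow.

Raising degrees before applying the determinant method is an idea of Ellenberg, Lawrence and Venkatesh [ELV], who use étale covers. See [Mm] for torsion level covers of Hilbert modular varieties. Our induction follows the pattern of [ELV] and of the Pila–Wilkie theorem.

### Conventions

Varieties are over $\overline{\mathbb Q}\subset\mathbb C$ unless stated otherwise. Subvarieties are closed and irreducible. The degree of a point is the degree over $\mathbb Q$ of its field of definition. We always take $X\ge3$.

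Products of projective spaces carry the Segre embedding. The degree of a locally closed set is the sum of the degrees of the closures of its components. We use the following standard facts freely.

- $\deg(V\cap W)\le\deg V\cdot\deg W$ (Bézout's inequality).
- Projecting a product of affine or projective spaces onto some of its factors does not increase degrees.
- A projective variety of degree at most $E$ is the common zero set of forms of degree $E$.
- A nonzero polynomial of degree $\ell$ in $r+1$ variables has at most $\ell(\#\Omega)^r$ zeros in $\Omega^{r+1}$, for $\Omega$ finite (Schwartz–Zippel).

## 2. The determinant method for points of bounded degree

We use the following theorem of Broberg [Br]; see also [ELV, §2].

> Let $V\subset\mathbb P^L_{\mathbb Q}$ be irreducible of dimension $r\geq1$ and degree $\delta$, and let $\theta>0$. The rational points of $V$ of height at most $Y$ lie on $O(Y^{(r+1)\delta^{-1/r}+\theta})$ hypersurfaces of degree $O(1)$, none containing $V$. The constants depend only on $L,\delta,\theta$.

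The same holds if $V$ is a variety over $\overline{\mathbb Q}$ that is not defined over $\mathbb Q$. Its rational points then lie on a conjugate $V^\sigma\ne V$, and one hypersurface of degree $\delta$ suffices.

**Proposition 2.1.** *Given $k,D\geq1$ and $\eta>0$, there is an integer $\Delta\geq1$ with the following property. Let $V\subset\mathbb P^k$ be a subvariety with $\Delta<\deg V\le E$, and let $Y\ge1$. The points of $V$ of degree at most $D$ and height at most $Y$ lie on $O(Y^\eta)$ proper subvarieties of $V$ of degree $O(1)$. The constants depend only on $k,D,\eta,E$.*

*Proof.* Put $L=kD$ and $\theta=\eta/(2L^2)$. Choose $\Delta\ge D^k$ with $(L+1)(\Delta/D^k)^{-1/L}\le\theta$. After setting aside a section of $V$ by a coordinate hyperplane, we may work in $\mathbb A^k$.

Define $R\subset\mathbb A^k\times\mathbb A^L$ by the $k$ equations
$$x_i^D+\sum_{0\le j<D}a_{ij}x_i^j=0 .$$
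Let $p$ and $q$ be its projections to $\mathbb A^k$ and $\mathbb A^L$. The map $q$ is finite. Each point $x$ to be covered lifts to some $(x,a)\in R$ with $a\in\mathbb Q^L$ and $H(a)\le(2Y)^L$: use the minimal polynomial of $x_i$, multiplied by a power of the variable.

Start with the components of $p^{-1}(V)$. They have bounded total degree and dimension at most $L$. Let $Z\subset p^{-1}(V)$ be any subvariety of bounded degree. If $p(Z)$ is not dense in $V$, we keep its closure as one of the required subvarieties.

Otherwise $\dim q(Z)=\dim Z\ge1$. Since $Z$ is a component of $q^{-1}(q(Z))$,
$$\Delta<\deg V\le\deg Z\le D^k\deg q(Z).$$
Apply Broberg's theorem to $q(Z)$. It places the lifted points of $Z$ on $O(Y^{2L\theta})=O(Y^{\eta/L})$ proper subvarieties of $Z$ of bounded degree. Repeat with each of these. The dimension drops each time, so there are at most $L$ rounds. ∎

## 3. The covering theorem

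A *family* consists of a locally closed set $S\subset\mathbb P^m$, a closed set $\mathcal X\subset S\times\mathbb P^N$, and a morphism $f:\mathcal X\to\mathcal X$ of the form $(s,x)\mapsto(s,f_s(x))$. Locally on $S$, we require $f_s$ to be given by $N+1$ forms of degree $d\ge2$ that have regular coefficients and no common zero on $\mathcal X$. Constants may depend on the family.

The Nullstellensatz gives $|h(f_s(x))-d\,h(x)|\ll1+h(s)$. Telescoping yields the estimate of Call and Silverman [CS, Thm. 3.1]:
$$|\hat h_{f_s}(x)-h(x)|\le C_0(1+h(s)).\tag{3.1}$$
We want to cover the set
$$\Sigma(D,c,X)=\{(s,x)\in\mathcal X \text{ of degree}\le D:\ H(s)\le X,\ \hat h_{f_s}(x)\le c\log X\}.$$
It is finite, by (3.1) and Northcott's theorem.

For a subvariety $Z$ of $\mathcal X$, or of $\mathcal X_{\mathbb C}$, put
$$\Gamma_n(Z)=\{(s,x,f_s^n(x)):(s,x)\in Z\},\qquad \delta_n(Z)=\deg\Gamma_n(Z).$$
For a subvariety $Z'\subset Z$ we have $\Gamma_n(Z')=\Gamma_n(Z)\cap(Z'\times\mathbb P^N)$. Hence, with $\kappa=2^{m+2N}$,
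$$\deg Z\le\delta_n(Z),\qquad \delta_n(Z')\le\kappa\,\delta_n(Z)\deg Z'.\tag{3.2}$$
Taking for $Z$ a component of $\mathcal X$ shows that $\delta_n(Z')\ll_n\deg Z'$.

Call $Z$ *$e$-stable* if $\delta_n(Z)\le e$ for all $n\ge0$. Points are $1$-stable. By (3.2), a subvariety $Z'$ of an $e$-stable variety is $(\kappa e\deg Z')$-stable.

The next lemma says that stability can be tested in finite time. It is related to the height gap of Y. Zhang [YZ].

**Lemma 3.1.** *For each $e$ there is $n_0$ such that every subvariety $Z\subset\mathcal X_{\mathbb C}$ with $\delta_n(Z)\le e$ for $0\le n\le n_0$ is $e$-stable. Moreover, the union of the positive-dimensional $e$-stable subvarieties of $\mathcal X_{\mathbb C}$ is constructible.*

*Proof.* Such a $Z$ has degree at most $e$. By the theory of Chow varieties, the subvarieties of degree at most $e$ are the fibres $Z_u$ of finitely many closed sets $\mathcal Z\subset\mathcal X_{\mathbb C}\times T$, with $T$ a variety. Subdivide $T$, using generic smoothness. We may then assume that the fibres have constant dimension $r$, and that some open $\mathcal Z^\circ\subset\mathcal Z$ is smooth over $T$ and meets every fibre.

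We claim that $\{u\in T:\delta_n(Z_u)>e\}$ is open. Let $u_0$ belong to this set. A general linear space $\Lambda$ of codimension $r$ meets $\Gamma_n(Z^\circ_{u_0})$ transversally in more than $e$ points. As $u$ varies, the transversal intersection points of $\Lambda$ with $\Gamma_n(Z_u^\circ)$ form a separated étale scheme over $T$. The cardinality of its fibres is lower semicontinuous. So for $u$ in a neighbourhood of $u_0$ there are more than $e$ isolated intersection points, and $\delta_n(Z_u)>e$ by Bézout's inequality. This proves the claim.

The sets $T_n=\{u:\delta_j(Z_u)\le e\text{ for all }j\le n\}$ are therefore closed. They decrease, so they stabilize at some $n_0$. The last assertion follows from Chevalley's theorem, applied to the part of $\mathcal Z$ over $T_{n_0}$. ∎

**Theorem 3.2 (Covering theorem).** *Given $D,E\geq1$ and $\varepsilon>0$, there are $c,e,C>0$ with the following property. For every subvariety $Z\subset\mathcal X$ of degree at most $E$ and every $X\geq3$, the set $Z\cap\Sigma(D,c,X)$ is covered by at most $CX^\varepsilon$ subvarieties of $Z$ that are $e$-stable.*

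*Proof.* We use induction on $\dim Z$, for all $E$ and $\varepsilon$ at once. Dimension zero is trivial.

Put $A=3+4C_0$. Suppose that $(s,x)\in\Sigma(D,c,X)$ and $cd^n\le1$. Then $x$ and $f_s^n(x)$ have canonical height at most $\log X$. By (3.1), their Weil heights are at most $(1+2C_0)\log X$. Thus
$$H(s,x,f_s^n(x))\le X^A.\tag{3.3}$$
This point has degree at most $D'=D[K_0:\mathbb Q]$, where $K_0$ is a number field over which the family is defined.

Take $\Delta$ from Proposition 2.1, for the Segre space of $\mathbb P^m\times\mathbb P^N\times\mathbb P^N$, the degree $D'$, and $\eta=\varepsilon/(2A)$. Take $n_0$ from Lemma 3.1 with $e=\Delta$. We require $c\le d^{-n_0}$.

If $Z$ is $\Delta$-stable, then $Z$ itself is the required cover. Otherwise there is $n\le n_0$ with $\delta_n(Z)>\Delta$. Also $\delta_n(Z)$ is bounded in terms of $E$ and $n_0$.

Apply Proposition 2.1 to the closure of $\Gamma_n(Z)$, using (3.3). The projection $\Gamma_n(Z)\to Z$ is an isomorphism. So $Z\cap\Sigma(D,c,X)$ lies on $O(X^{\varepsilon/2})$ proper subvarieties of $Z$, of degree at most some $E'$ independent of $Z$ and $X$.

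Apply the induction hypothesis, with $E'$ and $\varepsilon/2$, to each of these. If it supplies constants $c'$ and $e'$, take $c=\min\{c',d^{-n_0}\}$ and $e=\max\{e',\Delta\}$. ∎

## 4. Preperiodic points

For $a<b$, let $P_{a,b}\subset\mathcal X$ be the closed set where $f^a=f^b$. It contains no curve in a fibre over $S$, because $f^a$ and $f^b$ pull $\mathcal O(1)$ back to bundles of different degrees on such a curve. Hence $P_{a,b}$ is finite over $S$.

Call a subvariety *preperiodic* if it lies in some $P_{a,b}$. Any finitely many of these lie in a common $P_{a,b}$. Say that a subvariety has *complexity at most $C$* if it has degree at most $C$ and its projective closure is defined over a number field of degree at most $C$.

**Proposition 4.1.** *Given $D,E,\varepsilon$, there is $C$ with the following property. Let $Z\subset\mathcal X$ be a subvariety of degree at most $E$. The preperiodic points $(s,x)\in Z$ of degree at most $D$ with $H(s)\le X$ lie on at most $CX^\varepsilon$ preperiodic subvarieties of $Z$ of complexity at most $C$.*

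*Proof.* Let $\Pi$ be this finite set of points, and choose $a<b$ with $\Pi\subset P_{a,b}$. Cover $\Pi$ as in Theorem 3.2. We refine each $e$-stable member $W$ as follows.

1. If $W\not\subset P_{a,b}$, replace $W$ by the components of $W\cap P_{a,b}$. This set is the projection of $\Gamma_a(W)\cap\Gamma_b(W)$. So it has degree at most $e^2$, however large $a$ and $b$ are.
2. Otherwise, if a form of degree $e$ on the Segre space vanishes on $W\cap\Pi$ but not on $W$, replace $W$ by the components of its zero set in $W$.

Each step replaces $W$ by boundedly many subvarieties of smaller dimension. By (3.2) they are $e'$-stable, with $e'$ depending only on $e,m,N$. Repeat with $e'$ in place of $e$. The process ends after at most $m+N+1$ rounds.

Let $W$ be a member to which neither step applies. It is preperiodic. For the current value of $e$, the forms of degree $e$ vanishing on $W$ are exactly those vanishing on $W\cap\Pi$. By linear algebra, boundedly many points of $W\cap\Pi$ already define this space of forms. These forms cut out the closure of $W$, which is therefore defined over a field of bounded degree. ∎

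For the rest of this section, $S\subset\mathbb P^m$ is a dense open set and $\mathcal X=S\times\mathbb P^N$. Taking $Z=\{s\}\times\mathbb P^N$ in Proposition 4.1 gives
$$\#\{x:(s,x)\text{ is preperiodic of degree}\le D\}\ll_{D,\varepsilon}H(s)^\varepsilon.\tag{4.1}$$

**Proposition 4.2.** *Fix $D$ and $\varepsilon$. Let $\Lambda\subset\mathbb P^m$ be a linear subspace of positive dimension that meets $S$ and has a basis of integer vectors of length at most $T$. There is a collection $\mathcal W_\Lambda$ of $O(T)$ preperiodic subvarieties, each with $O(1)$ points in every fibre over $S$, with the following property.*

*For every $X$ there is a hypersurface $G$ of $\Lambda$, possibly reducible, of degree $O(X^\varepsilon)$, such that every preperiodic $(s,x)$ of degree at most $D$ with $s\in\Lambda\setminus G$ and $H(s)\le X$ lies on a member of $\mathcal W_\Lambda$.*

*The implied constants are independent of $\Lambda$, $T$ and $X$.*

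*Proof.* The variety $Z=(\Lambda\cap S)\times\mathbb P^N$ has degree at most $2^{m+N}$. Let $C$ be the corresponding constant in Proposition 4.1. Let $\mathcal W_\Lambda$ consist of all preperiodic subvarieties of $Z$ of complexity at most $C$ that dominate $\Lambda$. Each is finite and surjective over $\Lambda\cap S$, with fibres of size $O(1)$ by Bézout's inequality.

The members of the cover in Proposition 4.1 that do not dominate $\Lambda$ project into hypersurfaces of $\Lambda$ of bounded degree. Let $G$ be the union of these.

It remains to bound $\#\mathcal W_\Lambda$. Take $k$ distinct members. The projections of their pairwise intersections, together with $\Lambda\setminus S$, lie in a hypersurface of $\Lambda$ of degree $O(k^2)$. By Schwartz–Zippel, some $s\in\Lambda(\mathbb Q)$ with $H(s)\ll Tk^2$ avoids it. Above $s$ we then have $k$ distinct preperiodic points, of degree bounded in terms of $C$. By (4.1), $k\ll(Tk^2)^{1/3}$. Hence $k\ll T$. ∎

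**Proof of Theorem 2.** By Schanuel's theorem, $\mathbb P^m(K)$ has $\asymp X^{D(m+1)}$ points of height at most $X$. Each has coordinates in $\mathcal O_K$ all of whose conjugates are $O(X)$, and there are $O(X^D)$ such integers. By Schwartz–Zippel, a hypersurface of degree $\ell$ contains $O(\ell X^{Dm})$ of these points. If $m=1$, it contains at most $\ell$.

Apply Proposition 4.2 with $\Lambda=\mathbb P^m$, $T=1$ and $\varepsilon<1/2$. Choose $a<b$ such that $P_{a,b}$ contains every member of $\mathcal W_\Lambda$. This choice does not depend on $X$.

The closure of a point of $\mathrm{Prep}(f,K(S))$ is finite and birational over the normal variety $S$, so it is a section. Any $k$ such sections are disjoint away from a hypersurface of $\mathbb P^m$. Since $\#\mathrm{Prep}(f_t,K)=O(1)$ for a set of $t$ of density one, $k=O(1)$. So $\mathrm{Prep}(f,K(S))$ is finite, and specialization is injective away from a fixed hypersurface.

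The $K$-irreducible components of $P_{a,b}$ of degree one over $S$ are among these sections. The $K$-points of the other components project into a fixed thin set $\Theta\subset\mathbb P^m(K)$. Thus specialization is surjective whenever $H(t)\le X$ and $t\notin\Theta\cup G$.

A thin set has $O(X^{D(m+1/2)+\varepsilon})$ points of height at most $X$, and $O(X^D)$ if $m=1$ [Se, §§9.7, 13.1]. This proves the first assertion. The second follows from the first and (4.1). ∎

## 5. Proof of Theorem 1

When $D\ge\nu$, a hypersurface of $\mathbb P^\nu$ can contain very many points of degree $D$, because a rational line does. We show that lines are the only obstruction, and then treat them separately.

Put $\beta=D(\max\{D,\nu\}+1)$. Then
$$\#\mathcal F(X)\gg X^\beta.\tag{5.1}$$
Indeed, one field of degree $D$ supplies $\gg X^{D(\nu+1)}$ points. One rational line meeting $\mathrm{End}$ supplies $\gg X^{D(D+1)}$ points, corresponding to irreducible integer polynomials of degree $D$.

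Call a point of $\mathbb P^\nu$ *linear* if $D\ge\nu$, the point has degree exactly $D$, and it lies on a line defined over $\mathbb Q$.

**Lemma 5.1.** *Let $k\ge3$ and $C\geq1$. There is $\delta_1=\delta_1(k)>0$ such that only $O_{k,C}(Y^{k+1-\delta_1})$ integral binary forms $F$ of degree $k$, irreducible over $\mathbb Q$ and with coefficients at most $CY$ in absolute value, define a field $K$ with $|d_K|\le CY^{2k-4}$.*

*Proof.* We have $\operatorname{disc}F=w^2d_K$, where the positive integer $w$ is the index of the order attached to $F$ [BM]. Make a unimodular change of the $k+1$ coefficients so that $\operatorname{disc}F$ is a polynomial of degree $r=2k-2$ in the first variable $z$, with constant leading coefficient $a\ne0$.

If $|\operatorname{disc}F|\le Y^{r-1}$, then for fixed values of the other variables, $z$ lies within $O(Y^{1-1/r})$ of a root. This accounts for $O(Y^{k+1-1/r})$ forms. For the others, $w^2\gg Y$.

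We use the following case of the tail estimate of Bhargava, Shankar and Wang [BSW, Thm. 5]. For some $\delta_2=\delta_2(k)>0$, only $O(Y^{k+1-\delta_2})$ forms with coefficients $O(Y)$ have discriminant divisible by the square of a squarefree integer exceeding $Y^{1/(20k)}$.

So we may assume that $\operatorname{rad}(w)\le Y^{1/(20k)}$. For large $Y$, the discriminant then has a divisor $q\in[Y^{1/2},Y]$ with $\operatorname{rad}(q)\le Y^{1/(20k)}$. De Bruijn's bound $\sum_{q\le Y}1/\operatorname{rad}(q)\ll Y^\varepsilon$ [LM, Lemma 2.9] shows that there are $O(Y^{1/(20k)+\varepsilon})$ such $q$.

Fix $q$ and the variables other than $z$. If $p^l\mid\operatorname{disc}F$, then $z$ is within $p$-adic distance $|p^l/a|_p^{1/r}$ of one of the $r$ roots. So the proportion of $z\bmod q$ with $q\mid\operatorname{disc}F$ is $O(q^{-1/r+\varepsilon})$, which is $O(Y^{-1/(4k)})$ for small $\varepsilon$. Since $q\le Y$, each $q$ accounts for $O(Y^{k+1-1/(4k)})$ forms. Summing over $q$ completes the proof. ∎

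**Lemma 5.2.** *There is $\delta=\delta(D,\nu)>0$ such that every hypersurface of degree $\ell$ in $\mathbb P^\nu$ contains $O_{D,\nu}(\ell X^{\beta-\delta})$ non-linear points of degree at most $D$ and height at most $X$.*

*Proof.* Rational points contribute $O(\ell X^\nu)$, by Schwartz–Zippel. Fix $2\le k\le D$ and put $Y=X^k$. Let $x=(x_0:\dots:x_\nu)$ have degree $k$ and height at most $X$, with coordinates in $K=\mathbb Q(x)$.

*A lattice.* Let $I$ be the fractional ideal generated by the $x_i$. For each embedding $\sigma:K\to\mathbb C$, put $\rho_\sigma=\max_i|\sigma x_i|$. Then
$$\prod_\sigma\rho_\sigma\le Y\,\mathrm NI.\tag{5.2}$$
Give the lattice $I$ the norm $\|y\|=\max_\sigma|\sigma y|/\rho_\sigma$. Let $\lambda_1\le\dots\le\lambda_k$ be its successive minima, attained at linearly independent elements $y_1,\dots,y_k$. Since $|\mathrm Ny_1|\ge\mathrm NI$, we have $Y\lambda_1^k\ge1$. Rescale the coordinates so that $y_1=1$.

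Let $j$ be least with $\mathbb Q(y_1,\dots,y_j)=K$. The $x_i$ generate $K$ and satisfy $\|x_i\|\le1$, so $\lambda_j\le1$. The elements $y_1,\dots,y_{j-1}$ lie in a proper subfield, so $j-1\le k/2$. Put
$$Q=(\lambda_1\lambda_j)^{-k/2}\in[1,Y].$$
The standard bound for lattice points in terms of successive minima gives
$$\#\{y\in I:\|y\|\le2\}\ll\prod_i\max\{1,\lambda_i^{-1}\}\le\lambda_1^{-(j-1)}\lambda_j^{-(k-j+1)}\le Q.\tag{5.3}$$

*A binary form.* Some combination $t$ of $y_1,\dots,y_j$ with bounded integer coefficients generates $K$. It satisfies $\|t\|\ll\lambda_j$. Since $1,t\in I$, the irreducible form
$$F(u,v)=(\mathrm NI)^{-1}\,\mathrm N_{K/\mathbb Q}(u+tv)$$
has integer coefficients. By (5.2), its coefficient of $u^{k-i}v^i$ is $O(Y\lambda_1^{k-i}\lambda_j^i)$. Each quantity $Y\lambda_1^{k-i}\lambda_j^i$ lies in $[1,Y]$.

Restrict $\lambda_1$ and $\lambda_j$ to dyadic intervals, at the cost of a factor $O(\log^2Y)$. Multiplying the coefficient bounds shows that there are $O((Y/Q)^{k+1})$ possible forms $F$.

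*Points with a given form.* Given $F$, there are at most $k$ choices of $t$, and $t$ determines $K$. The ideal $I^{-1}$ is integral of norm $F(1,0)\ll Y$, so there are $O(Y^\varepsilon)$ choices of $I$. Each $\rho_\sigma$ is at least $1$, and their product is at most $Y$. So there are $O(Y^\varepsilon)$ ways to place the $\rho_\sigma$ in dyadic intervals.

After these choices, (5.3) confines all the $x_i$ to one set of size $O(Q)$. By Schwartz–Zippel, each $F$ accounts for $O(\ell Y^\varepsilon Q^\nu)$ points of the hypersurface. The total for our dyadic range is
$$\ll\ell\,Y^\varepsilon(Y/Q)^{k+1}Q^\nu\le\ell\,Y^{\max\{k+1,\nu\}+\varepsilon}.\tag{5.4}$$
This suffices if $D<\nu$ or $k<D$, since then $k\max\{k+1,\nu\}<\beta$.

*The case $k=D\ge\nu$.* Now $X^\beta=Y^{k+1}$. Put $\eta=\delta_1(k)/(2\nu)$. If $Q>Y^\eta$, the first bound in (5.4) is $O(\ell Y^{k+1-\eta+\varepsilon})$, which suffices. So assume that $Q\le Y^\eta$.

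Since $x$ is not linear, some coordinate $y=x_i$ lies outside $\mathbb Q+\mathbb Qt$. Let $V_l$ be the $\mathbb Q$-span of $1,t,\dots,t^l$. Let $\phi:K\to\mathbb Q$ be a linear form with kernel $V_{k-2}$. The pairing $(u,v)\mapsto\phi(uv)$ is nondegenerate. The orthogonal complement of $V_{k-3}$ has dimension $2$ and contains $V_1$, so it equals $V_1$. Hence $yt^l\notin V_{k-2}$ for some $0\le l\le k-3$.

Thus $1,t,\dots,t^{k-2},yt^l$ is a basis of $K$. Each of its elements is a product of $k-2$ factors from $\{1,t,y\}$. It therefore lies in $I^{k-2}$, and its image under $\sigma$ is $O(\rho_\sigma^{k-2})$. Taking the determinant and using (5.2), we get $|d_K|^{1/2}\ll Y^{k-2}$.

By Lemma 5.1, only $O(Y^{k+1-\delta_1})$ forms $F$ occur. Each accounts for $O(\ell Y^{\delta_1/2+\varepsilon})$ points. ∎

**Proof of Theorem 1.** We use the universal family over $S=\mathrm{End}$, and write $p(f)=\#\mathrm{Prep}(f,\mathbb Q(f))$. Take $\delta$ from Lemma 5.2 and put $\varepsilon=\min\{\delta,1\}/3$.

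Apply Proposition 4.2 with $\Lambda=\mathbb P^\nu$. It gives $p(f)=O(1)$ for all $f\in\mathcal F(X)$ outside a hypersurface of degree $O(X^\varepsilon)$. By Lemma 5.2 and (4.1), the non-linear points on this hypersurface contribute $O(X^{\beta-\delta+2\varepsilon})$ to $\sum p(f)$. In view of (5.1), it remains to show that the linear points contribute $O(X^\beta)$. So assume that $D\ge\nu\geq5$.

Let $\Lambda$ be a rational line meeting $\mathrm{End}$. Choose a reduced basis $v,w$ of the corresponding primitive rank-two sublattice of $\mathbb Z^{\nu+1}$, with $|v|\le|w|$. A point of degree $D$ on $\Lambda$ has the form $tv+w$, where $t$ has a primitive minimal polynomial $\sum_i a_iz^{D-i}$. Since the basis is reduced,
$$H(tv+w)^D\asymp|a_0|\prod_\sigma\max\{|\sigma t|\,|v|,\ |w|\}.$$
If the point has height at most $X$, then $|a_i|\ll X^D|v|^{-i}|w|^{-(D-i)}$ for all $i$. As $a_0\ne0$, this forces $|w|\ll X$. So only $O(X^{2\nu+2})$ lines occur, and the number of such points on $\Lambda$ is
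$$\ll X^{\beta}(|v||w|)^{-D(D+1)/2}.$$

Apply Proposition 4.2 to $\Lambda$, with $T=|w|$. All but $O(X^\varepsilon)$ of these points satisfy $p(f)\ll|w|$. The others satisfy $p(f)\ll X^\varepsilon$, by (4.1). So the linear points contribute
$$\ll X^{2\nu+2+2\varepsilon}+X^\beta\sum_{v,w\in\mathbb Z^{\nu+1}\setminus\{0\}}|w|\,(|v||w|)^{-D(D+1)/2}.$$
Since $D\ge\nu\ge5$, we have $D(D+1)/2>\nu+2$. Hence the series converges and $2\nu+3<\beta$. The total is $O(X^\beta)$. ∎

## 6. Sparsity in moduli

Say that a family has *maximal variation* if both of the following hold.

- The map $\mathcal X\to S$ is smooth, with irreducible fibres of positive dimension.
- Each isomorphism class of triples $(\mathcal X_s,f_s,\mathcal O(1))$ occurs for only finitely many $s\in S(\mathbb C)$.

Call $(s,x)$ *$b$-confined* if there is a set $Y$, cut out in $\mathbb P^N$ by forms of degree $b$, with
$$x\in Y\subsetneq\mathcal X_s,\qquad f_s(Y)\subset Y.$$
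If $Y$ is finite, then $\#Y\le b^N$ by Bézout's inequality. By Chevalley's theorem, the $b$-confined points form a constructible set $W_b$. These sets increase with $b$. Their union is the set of points whose orbit is not Zariski dense in its fibre.

We use the following part of the geometric Northcott theorem of Gauthier and Vigny [GV, first theorem of §1.4 and its corollary]. For $\mathbb P^1$ it is due to Baker.

> For a non-isotrivial polarized endomorphism of a normal projective variety over a complex function field, a rational point of canonical height zero does not have Zariski dense orbit.

**Proposition 6.1.** *Suppose that the family has maximal variation. Given $D$ and $\varepsilon$, there are $b$ and $c>0$ such that all but $O(X^\varepsilon)$ points of $\Sigma(D,c,X)$ are $b$-confined.*

*Proof.* Apply Theorem 3.2 to the components of $\mathcal X$. All but $O(X^\varepsilon)$ points of $\Sigma(D,c,X)$ lie in the union $R$ of the positive-dimensional $e$-stable subvarieties of $\mathcal X_{\mathbb C}$. By Lemma 3.1, $R$ is constructible. We show that $R\subset W_b$ for some $b$.

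Let $z\in R$. By (3.2), $z$ lies on an irreducible curve $C\subset\mathcal X_{\mathbb C}$ for which $\delta_n(C)$ is bounded. Let $d_n$ be the degree of the pullback of $\mathcal O(1)$ under $(s,x)\mapsto f_s^n(x)$, on the smooth projective model of $C$. Then $d_n\le\delta_n(C)$, so $d_n$ is bounded. If $C$ lay in a fibre, we would have $d_n=d^nd_0$ with $d_0>0$. So $C$ has infinite image in $S$.

Pull the family back to the normalization $C'$ of $C$. By maximal variation, the result is not isotrivial. Its tautological section has canonical height $\lim d^{-n}d_n=0$. By the theorem of Gauthier and Vigny, the orbit of this section lies in a proper closed subset of the generic fibre.

The closure of that subset is flat over the smooth curve $C'$. So it meets every fibre in a proper closed subset. It contains all iterates of the section, so the orbit of $z$ is not dense in its fibre.

Thus $R\subset\bigcup_bW_b$. A countable cover of a complex constructible set by constructible sets has a finite subcover. This follows by Noetherian induction, because an irreducible complex variety is not a countable union of proper closed subsets. Hence $R\subset W_b$ for some $b$. ∎

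We also need a standard fact. If $\mu$ is a quasi-finite morphism between locally closed subsets of projective spaces, then
$$h(s)\ll1+h(\mu(s)),\qquad[\mathbb Q(s):\mathbb Q]\ll[\mathbb Q(\mu(s)):\mathbb Q].\tag{6.1}$$
Indeed, on a dense open set, each affine coordinate of $s$ is a root of a nonzero polynomial whose coefficients are fixed rational functions of $\mu(s)$. Noetherian induction handles the complement.

**Proof of Theorem 3.** The space $M$ is a geometric quotient, and the stabilizers are finite [Le]. Choose finitely many locally closed sets $S_i\subset\mathrm{End}$ that are quasi-finite over $M$ and whose images cover $M$. To find them, spread out a closed point of the generic fibre of $\mathrm{End}\to M$ and use Noetherian induction. The universal family over each $S_i$ has maximal variation. The conjugation maps $\mathrm{PGL}_{N+1}\times S_i\to\mathrm{End}$ are quasi-finite and jointly surjective.

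Let $f$ and $P$ be defined over a field of degree at most $D$, with $h_M(f)\le\log X$. Write $f=\gamma f_s\gamma^{-1}$ with $s\in S_i$, and put $x=\gamma^{-1}P$. Then $\hat h_{f_s}(x)=\hat h_f(P)$. By (6.1), there are constants $D'$ and $A\ge1$ such that $(s,x)$ has degree at most $D'$ and $H(s)\le X^A$.

Apply Proposition 6.1 to each $S_i$, with $D'$ and $\varepsilon/A$, and take the largest $b$ and the smallest $c$. Let $\mathcal E$ be the set of classes $[f]$ arising from pairs $(f,P)$, over fields of degree at most $D$, for which $P$ is not $b$-confined and
$$\hat h_f(P)\le c\max\{1,h_M(f)\}.$$
If $h_M(f)\le\log X$, such a pair gives a point of $\Sigma(D',c,X^A)$ that is not $b$-confined. So $\mathcal E$ has $O(X^\varepsilon)$ elements with $h_M\le\log X$. A point with dense orbit is never confined, which proves (b).

For (a), let $J\subset\mathrm{End}$ be the set of maps having a proper invariant set of positive dimension cut out by forms of degree $b$. It is constructible, defined over $\mathbb Q$, and invariant under conjugation. It is empty if $N=1$.

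Fakhruddin [Fk] proved that an endomorphism with algebraically independent coefficients has no preperiodic subvariety of dimension strictly between $0$ and $N$. (Here "preperiodic" means that the subvariety has finitely many forward images.) So $J$ is not dense. Let $U\subset M$ be the complement of the image of its closure.

If $[f]\in U\setminus\mathcal E$, every point of $\mathrm{Prep}(f,K)$ lies in a finite invariant set of at most $b^N$ points. It therefore satisfies $f^i(P)=f^j(P)$ for some $i<j\le b^N$. Each $P_{i,j}$ is finite over $\mathrm{End}$, so its fibres have bounded size. This proves (a).

Finally, let $N=1$ and $[f]\notin\mathcal E$, and let $P\in\mathbb P^1(K)$ be non-preperiodic. Conjugate $f$ over $K$ to the map $g$ for which $P,f(P),f^2(P)$ become $0,1,\infty$. The same $g$ is obtained from $f_s$ by moving $x,f_s(x),f_s^2(x)$ to $0,1,\infty$. By (3.1), (6.1) and (b),
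$$1+h(g)\ll1+h(s)+\hat h_f(P)\ll\hat h_f(P).$$
The minimal resultant $\mathfrak R_f$ divides the resultant ideal of $g$. So $\log\mathrm N\mathfrak R_f\ll1+h(g)$, and it suffices to decrease $c$ in (b). ∎

**Proof of Corollary 4.** The morphism $t\mapsto[z^2+t]$ is injective, and $h_M(z^2+t)\ll1+h(t)$. By Theorem 3, there is $B$ such that all rational cycles have length at most $B$, except for $O(X^\varepsilon)$ values of $t$.

For each $n\ge4$, the curve parametrizing points of exact period $n$ is irreducible of genus at least $2$ (Bousch; see [Mo]). By Faltings's theorem [Fa], only finitely many $t\in\mathbb Q$ have a rational cycle of length between $4$ and $B$. When there is no rational cycle of length greater than $3$, Poonen [Po] proved the bound $9$. ∎

**Proof of Theorem 5.** Let $\mathcal A_{g,3}$ be the fine moduli space of principally polarized abelian varieties with level $3$ structure, embedded in projective space by modular forms. Faltings's comparison of heights [Fa] gives $h(s)\ll\max\{1,h_F(A_s)\}$.

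The universal abelian scheme carries a symmetric, relatively ample line bundle $L$ inducing twice the polarization. Over the generic point of any subvariety of the base, a power of $L$ gives a projectively normal embedding. In this embedding, $[2]$ is given by quartic forms with no common zero on the abelian variety.

By spreading out and Noetherian induction, $\mathcal A_{g,3}$ is a finite union of locally closed sets over which $[2]$ defines a family with $d=4$. On each of these, the canonical height is a fixed multiple of the Néron–Tate height. These families have maximal variation. Indeed, an isomorphism of triples preserves the polarization and also the origin, which is the only fixed point of $[2]$.

A pair $(A,P)$ over $K$ acquires a level structure over $K(A[3])$, so it gives a point $(s,x)$ of bounded degree. Apply Proposition 6.1 as in the proof of Theorem 3. Outside $O(X^\varepsilon)$ classes, every $P\in A(K)$ of height at most $c\max\{1,h_F(A)\}$ then lies in a proper closed set $Y\subset A$ with $[2]Y\subset Y$, cut out by forms of bounded degree.

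We recall the classical description of such sets. The decreasing closed sets $[2^j]Y$ stabilize at a set whose components are permuted by $[2]$. Let $V$ be one of these components, with stabilizer $G$. For infinitely many powers $q$ of $2$ we have $[q]V=V$. The map $[q]:V\to V$ has degree $q^{2\dim V}$, and its general fibre is a coset of $G[q]$. Hence $\dim G=\dim V$. So $V$ is a translate $a+G$ of a proper abelian subvariety, with $(q-1)a\in G$.

It follows that a nonzero multiple of $P$ lies in a proper abelian subvariety. This proves (b). If $A$ is geometrically simple, then each $V$ is a point, so $Y$ is finite and of bounded size. Every torsion point of $A(K)$ then satisfies $(2^j-2^i)P=0$ for some bounded $i<j$. This proves (a). ∎
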